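\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\en}{\mathcal{E}}
\newcommand{\ang}[1]{\left< #1 \right>}
\newcommand{\SF}{S_{\mathrm{FP}}}
\newcommand{\SB}{S_{\mathrm{B}}}
\newcommand{\per}{\operatorname{Per}}

\title{Nonlocal Poincar\'{e} inequalities for kinetic equations\\ and the Helffer--Nier conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that a linear Boltzmann equation with an arbitrary confining potential $V$ relaxes exponentially fast in $L^2$ exactly when $e^{-V}dx$ satisfies a nonlocal Poincar\'{e} inequality whose kernel comes from Newton's equations. This inequality does not follow from the classical one. In dimension $d \geq 2$, every confining potential is a uniform limit of potentials for which neither the linear Boltzmann equation nor the kinetic Fokker--Planck equation has a spectral gap. When $d \geq 3$, the same failure occurs under the standard hypothesis $s|\nabla V|^2 - \Delta V \rightarrow \infty$. We also show that the conjecture of Helffer and Nier on Fokker--Planck operators and Witten Laplacians is false in every dimension, and false for polynomial potentials when $d \geq 2$.
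\end{abstract}

\section{Introduction}
\subsection{Background}

Let $V$ be a potential on $\R^d$ and let $d\mu = e^{-V} dx$. This note concerns the role in kinetic theory of inequalities of the form
\begin{equation} \int |f|^2 d\mu \leq C \int_{\R^d \times \R^d} |f(x) - f(y)|^2 dJ(x,y), \qquad \int f d\mu = 0. \label{nonlocal} \end{equation}
Mouhot, Russ, and Sire \cite{mrs} proved \eqref{nonlocal} for kernels of fractional order under the hypothesis
\begin{equation} s |\nabla V(x)|^2 - \Delta V(x) \rightarrow \infty \mbox{ as } |x| \rightarrow \infty \label{cond} \end{equation}
for some $s < \frac12$. Gressman \cite{gressman} showed that a bounded kernel supported where $|x-y| \leq 1$ already suffices. He extended the theory to general measure spaces and applied it to the seminorm arising from the Boltzmann operator without cutoff \cite{gs}. In that application the variable is the velocity, and \eqref{nonlocal} measures how quickly collisions restore the Maxwellian distribution.

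When $x$ is the position and $V$ is an external potential, the question of relaxation is more delicate, because collisions do not act on $x$. This is the subject of hypocoercivity. Exponential decay has been proved for the kinetic Fokker--Planck and linear Boltzmann equations by H\'{e}rau and Nier \cite{hn2004}, H\'{e}rau \cite{herau}, Villani \cite{villani}, Dolbeault, Mouhot, and Schmeiser \cite{dms}, Cao, Lu, and Wang \cite{clw}, and many others (see \cite{el,mw} for recent developments). The basic input is the classical Poincar\'{e} inequality
\begin{equation} \int |f|^2 d\mu \leq C \int |\nabla f|^2 d\mu, \qquad \int f d\mu = 0, \label{classical} \end{equation}
for which \eqref{cond} is the usual sufficient condition. It is supplemented by some control of the second derivatives of $V$, such as $|\nabla^2 V| \leq C(1+|\nabla V|)$.

Helffer and Nier proposed that the operator associated with the right-hand side of \eqref{classical}, the Witten Laplacian, should govern the kinetic problem by itself. Their conjecture \cite[Conjecture 1.2]{hn} is that, for smooth $V$,
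\begin{quote} the kinetic Fokker--Planck operator has compact resolvent if and only if the Witten Laplacian has compact resolvent. \end{quote}
They proved the ``only if'' part. The converse has been obtained under various additional hypotheses in \cite{hn2004,hn} and by Li \cite{li}, Ben Said, Nier, and Viola \cite{bnv}, and Ben Said \cite{bensaid}. To our knowledge it has remained open in general, even for polynomials.

We will see that, for the linear Boltzmann equation, the inequality which decides relaxation is not \eqref{classical} but a particular instance of \eqref{nonlocal}. We will then show that this inequality follows neither from \eqref{classical} nor from \eqref{cond}, and we will disprove the conjecture.

\subsection{The main theorems}

All potentials are smooth. A potential will be called \emph{confining} when it is bounded below and $\mu$ is finite. Let $\gamma$ be the standard Gaussian measure on $\R^d$ and let $\nu := \mu \otimes \gamma$. Unmarked norms and inner products are those of $L^2(\nu)$, and functions of $x$ are regarded as functions of $(x,v)$. We study $L := T + S$, where
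\[ T := v \cdot \nabla_x - \nabla V(x) \cdot \nabla_v \]
and $S$ is one of the collision operators
\[ \SF g := \Delta_v g - v \cdot \nabla_v g, \qquad \SB g(v) := \int \sigma(v,w) \left[ g(w) - g(v) \right] d\gamma(w). \]
The cross section $\sigma$ is symmetric and satisfies $0 < \sigma_0 \leq \sigma \leq \sigma_1 < \infty$.

The operator $L$ is always the closure of its restriction to $C_c^\infty(\R^{2d})$. When $S = \SF$ it is maximal dissipative for every smooth $V$ \cite[Chapter 5]{hn}, and $-L$ is unitarily equivalent to the operator of Helffer and Nier. When $V$ is confining, $P_t := e^{tL}$ is a Markov semigroup with invariant measure $\nu$ for either choice of $S$. In particular it is a contraction on $L^1(\nu)$ and on $L^2(\nu)$. The Witten Laplacian is the self-adjoint operator on $L^2(\mu)$ given by the form $\int |\nabla f|^2 d\mu$. It is unitarily equivalent to $-\Delta + \frac14 |\nabla V|^2 - \frac12 \Delta V$, so it has compact resolvent whenever \eqref{cond} holds for some $s \leq \frac12$.

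Write $\|P_t\|_0$ for the norm of $P_t$ on functions of mean zero. The semigroup is \emph{hypocoercive} if $\|P_t\|_0 \leq C e^{-ct}$ for some $c > 0$. As usual, $A \lesssim B$ means that $A \leq CB$ for a constant $C$ independent of the functions involved. Finally, let $(x_t,v_t)$ be the solution of Newton's equations $\dot x_t = v_t$, $\dot v_t = -\nabla V(x_t)$ with initial data $(x,v)$, and set
\[ \en(f) := \int_0^1 \int |f(x_t) - f(x)|^2 d\nu(x,v) \, dt. \]

The first result requires no information about the derivatives of $V$.
\begin{theorem} \label{charthm}
Let $V$ be confining and let $S = \SB$. Let $\Lambda \geq 0$ be the largest constant such that
\begin{equation} \Lambda \int |f|^2 d\mu \leq \en(f) \label{newton} \end{equation}
for all $f \in L^2(\mu)$ of mean zero. Then $P_t$ is hypocoercive if and only if $\Lambda > 0$. Moreover,
\begin{equation} \Lambda \lesssim 1 - \|P_2\|_0^2 \lesssim \Lambda \label{twosided} \end{equation}
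with implied constants depending only on $\sigma_0$ and $\sigma_1$.
\end{theorem}

The next two results describe how relaxation can fail. A confining potential will be called \emph{stagnant} if there are unit vectors $g_n \in L^2(\nu)$ with disjoint supports such that
\begin{equation} \ang{P_t g_n, g_n} \rightarrow 1 \mbox{ for every } t \geq 0, \label{stagnant} \end{equation}
both for $\SF$ and for every $\SB$. Such vectors tend weakly to zero, and $\ang{(1-L)^{-1} g_n, g_n} \rightarrow 1$. A stagnant potential therefore has three properties: $\|P_t\|_0 = 1$ for all $t$, the resolvent of $L$ is not compact, and $\Lambda = 0$.

\begin{theorem} \label{densethm}
Let $d \geq 2$, let $V_0$ be any confining potential, and let $\epsilon > 0$. There is a stagnant potential $V$ such that $0 \leq V - V_0 \leq \epsilon$ on $\R^d$ and $V - V_0 \rightarrow 0$ at infinity.
\end{theorem}

\begin{theorem} \label{condthm}
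For every $d \geq 3$ and every $s > 0$ there is a stagnant potential which satisfies \eqref{cond}.
\end{theorem}

These theorems already contradict the conjecture. The following corollary adds the one-dimensional and polynomial cases.
\begin{corollary} \label{hncor}
In each of the following cases the Witten Laplacian has compact resolvent, but $T + \SF$ does not.
\begin{enumerate}
\item For every $d \geq 1$, there is such a potential which is stagnant and for which $\mu$ satisfies a logarithmic Sobolev inequality.
\item For every $d \geq 2$, one may take the polynomial
\[ V(x) = x_1^3 x_2^3 - 3 x_1 x_2 + \tfrac12 (x_3^2 + \cdots + x_d^2). \]
\end{enumerate}
\end{corollary}

\subsection{Comments and examples}

1. The inequality \eqref{newton} has the form \eqref{nonlocal}, with $J$ the time average of the distribution of $(x,x_t)$. Since $\nu$ is invariant under the flow, $\en(f) \leq \frac13 \int |\nabla f|^2 d\mu$, so \eqref{newton} implies \eqref{classical}. The kernels in \cite{gressman,mrs} depend on $V$ only through a weight. Here $V$ also bends the trajectories, and this is the source of all the counterexamples. Theorem \ref{charthm} is in the spirit of the control conditions of Han-Kwan and L\'{e}autaud \cite{hkl}, who treat degenerate cross sections when the position space is compact.

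2. A bounded change of $V$ preserves the Poincar\'{e} and logarithmic Sobolev inequalities \cite{hs}, the isoperimetric profile up to constants, and the compactness of the resolvent of the Witten Laplacian. Theorem \ref{densethm} thus shows that when $d \geq 2$, \emph{no} such property of $\mu$ can imply hypocoercivity, and the conjecture cannot be repaired by strengthening its hypothesis in this direction. The mechanism is a dilute cloud of small, weak bumps. It hardly changes $\mu$, but it randomizes the direction of motion over an arbitrarily short distance.

3. The restriction $d \geq 2$ in theorem \ref{densethm} is necessary. On the line, a fast particle crosses every low barrier, and \eqref{newton} reduces to the unit-scale inequality of \cite{gressman}:
\begin{corollary}
Suppose that $d=1$, that $V$ is confining, and that $|V(x) - V(y)| \leq M$ whenever $|x-y| \leq 1$. Then $T + \SB$ generates a hypocoercive semigroup if and only if \eqref{classical} holds.
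\end{corollary}
\begin{proof}
Necessity follows from theorem \ref{charthm} and comment 1. For sufficiency, take $v > 0$ with $M+1 \leq \frac12 v^2 \leq M+2$. The trajectory from $(x,v)$ crosses $[x,x+1]$ with speed between $\sqrt{2}$ and $2\sqrt{M+1}$, hence in time less than $1$. It follows that
\[ \int \int_x^{x+1} |f(y) - f(x)|^2 dy \, d\mu(x) \lesssim \en(f). \]
Let $\tilde f(x) := \int \rho(y-x) f(y) dy$, where $\rho \in C_c^\infty(0,1)$ has integral $1$. The inner integral above dominates a constant multiple of $|\tilde f(x) - f(x)|^2 + |\tilde f'(x)|^2$. Applying \eqref{classical} to $\tilde f$ minus its mean gives $\Lambda > 0$.
\end{proof}
In particular, no bounded perturbation of $\sqrt{1+x^2}$ is stagnant.

4. For convex confining potentials the conjecture is true, whatever the size of the Hessian. Suppose first that $V(x)/|x| \rightarrow \infty$. We use a virial computation, similar to the Lyapunov functions of Wu \cite{wu}. Let $b(x) := x/\sqrt{1+|x|^2}$, so that $b \cdot \nabla V \rightarrow \infty$ by convexity, and let $\psi := \arctan(b \cdot v)$. For $L = T + \SF$ and $g \in C_c^\infty$, integration by parts gives
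\[ \int g^2 \, \frac{b \cdot \nabla V - v \cdot (\nabla b) v}{1 + (b \cdot v)^2} \, d\nu = 2 \ang{Lg, \psi g} + 2 \ang{\nabla_v g, \nabla_v (\psi g)}. \]
Since $\|\nabla_v g\|^2 = -\ang{Lg,g}$ and $\| \, |v| g \| \lesssim \|\nabla_v g\| + \|g\|$, we obtain
\[ \int \left( |v|^2 + \frac{(b \cdot \nabla V)_+}{1+|v|^2} \right) g^2 d\nu \lesssim \|g\|^2 + \|Lg\|^2. \]
The weight tends to infinity, so H\"{o}rmander's local subelliptic estimate \cite{hormander} shows that the resolvent is compact.

If $V(x)/|x|$ does not tend to infinity, convexity gives a unit vector $e$ with $e \cdot \nabla V \leq C$ everywhere. The density of $x \cdot e$ is then log-concave, and its logarithm is Lipschitz near $+\infty$. Translates of a bump function of $x \cdot e$ show that the Witten Laplacian does not have compact resolvent.

5. The construction in theorem \ref{densethm} uses very little about $S$. For any given operator in $v$ which annihilates constants and is continuous from $C_c^\infty$ to $L^2(\gamma)$, it produces a potential and a disjointly supported sequence with $\|Lg_n\| = o(\|g_n\|)$. The operator may also be multiplied by a locally bounded function of $x$. This covers the linearized Boltzmann operator for hard potentials, with or without cutoff.

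6. Some questions are not settled here. Theorem \ref{charthm} is proved only for $\SB$. We do not know whether theorem \ref{condthm} holds for $d = 2$. The polynomial in corollary \ref{hncor} is unbounded below, as the conjecture permits, and we make no claim about nonconvex polynomials which are bounded below.

\section{The proof of theorem \ref{charthm}}

The comparison of a damped evolution with the undamped one is an idea of Haraux \cite{haraux}. Here it is combined with time reversal, which eliminates the velocity variable.

Since $V$ is bounded below, the flow is complete, and $e^{tT} g = g(x_t,v_t)$ is a unitary group. Let $\Pi$ denote integration in $v$ against $\gamma$. The bounds on $\sigma$ give
\[ \sigma_0 \|(I-\Pi) g\|^2 \leq -\ang{Sg,g} \leq \sigma_1 \|(I-\Pi)g\|^2, \qquad \|Sg\| \leq \sigma_1 \|(I-\Pi)g\|. \]
For a given $g$, put $a(t) := \|(I-\Pi) P_t g\|$. The energy identity and Duhamel's formula yield
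\begin{gather}
2\sigma_0 \int_0^\tau a^2 dt \leq \|g\|^2 - \|P_\tau g\|^2 \leq 2 \sigma_1 \int_0^\tau a^2 dt, \label{energy} \\
\|P_{r+t} g - e^{tT} P_r g\| \leq \sigma_1 \int_r^{r+t} a(u) du. \label{duhamel}
\end{gather}
For $f \in L^2(\mu)$, put $n(t) := \|e^{tT} f - f\|$, so that $\en(f) = \int_0^1 n^2 dt$. The function $n$ is even and subadditive. Averaging $n(t) \leq n(r) + n(t-r)$ over $r \in [0,1]$ shows that $n(t) \leq 3 \en(f)^{1/2}$ for $0 \leq t \leq 1$. Consequently $n(t) \leq 3(1+t) \en(f)^{1/2}$ for all $t \geq 0$.

First take $g = f$ of mean zero. Since $(I-\Pi)f = 0$, \eqref{duhamel} gives $a(t) \leq n(t) + \sigma_1 \int_0^t a$. By Gronwall's inequality and \eqref{energy},
\[ \|f\|^2 - \|P_\tau f\|^2 \leq C(\tau,\sigma_1) \en(f). \]
Thus $1 - \|P_\tau\|_0^2 \leq C(\tau,\sigma_1) \Lambda$ for every $\tau$. This proves the upper bound in \eqref{twosided}, and it shows that hypocoercivity forces $\Lambda > 0$.

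For the converse, let $g$ be any function of mean zero and set $\eta^2 := \|g\|^2 - \|P_2 g\|^2$. By \eqref{energy} there is an $r \in [0,1]$ with $a(r) \lesssim \eta$. Let $f := \Pi P_r g$, which has mean zero. For $0 \leq t \leq 1$, \eqref{duhamel} gives $\|P_{r+t} g - e^{tT} f\| \lesssim \eta$, and therefore
\[ \|(I-\Pi) e^{tT} f\| \lesssim a(r+t) + \eta. \]
Let $Rg(x,v) := g(x,-v)$. Time reversal gives $R e^{tT} f = e^{-tT} f$, and $R\Pi = \Pi$. Hence
\[ n(2t) = \|e^{tT} f - e^{-tT} f\| = \|(I-R) e^{tT} f\| \leq 2 \|(I-\Pi) e^{tT} f\|. \]
Squaring and integrating over $t \in [0,\frac12]$, we find that $\en(f) \lesssim \eta^2$. Finally,
\[ \|g\|^2 \leq \eta^2 + \|P_r g\|^2 = \eta^2 + a(r)^2 + \|f\|^2. \]
Multiplying by $\Lambda \leq 4$ and using \eqref{newton} gives $\Lambda \|g\|^2 \lesssim \eta^2$. This is the lower bound in \eqref{twosided}, and the semigroup property turns it into exponential decay when $\Lambda > 0$. \qed

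\section{The proof of theorem \ref{densethm}}

Let $\mathcal{D}$ be the class of smooth functions which vanish for large $|x|$ and are independent of $v$ for large $|v|$. Cutting off in $v$ shows that $\mathcal{D}$ lies in the domain of $L$. We have $\|P_t g - g\| \leq t \|Lg\|$, and the spectral gap of $\SF$ gives $\|\SB g\| \leq \sigma_1 \|\SF g\|$. A confining potential is therefore stagnant as soon as there are nonzero $g_n \in \mathcal{D}$, with disjoint supports, such that
\begin{equation} \|T g_n\| + \|\SF g_n\| = o(\|g_n\|). \label{quasimode} \end{equation}

We will obtain such functions by adding a corrector to a function of $x$, as in homogenization theory. What is needed is a medium of small amplitude in which there is almost no ballistic motion. For a potential $W(y)$, write $T_W := v \cdot \nabla_y - \nabla W(y) \cdot \nabla_v$.

\begin{lemma} \label{medium}
Let $d \geq 2$ and $\epsilon, \delta > 0$. There are random smooth functions $W : \R^d \rightarrow [0,\epsilon]$ and $\chi : \R^d \times \R^d \rightarrow \R^d$ such that, for every $y$,
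\begin{equation} \E \int |v + T_W \chi(y,v)|^2 d\gamma(v) \leq \delta^2. \label{corrector} \end{equation}
The function $\chi$ and each of its derivatives are bounded by deterministic constants, and $\chi(y,v) = 0$ when $|v|$ exceeds a deterministic constant.
\end{lemma}

\begin{proof}
The medium will be a dilute Lorentz gas. The limiting argument below is that of Gallavotti \cite{gallavotti} (see also Spohn \cite{spohn}); we include it for completeness.

Fix a smooth radial function $w : \R^d \rightarrow [0,\epsilon]$ which vanishes outside the unit ball and has strictly negative radial derivative for $0 < |y| < 1$. Suppose a particle of speed $u > 0$ enters the unit ball in the direction $e$. Its impact vector $b$ is the component orthogonal to $e$ of the vector from the point of entry to the center. Assume $0 < |b| < 1$. The force is central and repulsive, so the particle leaves the ball in finite time, with speed $u$ and direction
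\begin{equation} e \cos \theta - \frac{b}{|b|} \sin \theta, \qquad \theta = \theta(u,|b|) \in (0,\pi). \label{deflect} \end{equation}
The same rule holds for the potential $w(y/a)$ and the impact vector $ab$.

Let $\kappa$ be the volume of the unit ball of $\R^{d-1}$. For small $a > 0$, let $\omega$ be a Poisson point process in $\R^d$ of intensity $(\kappa a^{d-1})^{-1}$. Set
\[ W(y) := \sum_c w \left( \frac{y-c}{a} \right), \]
where $c$ runs over those points of $\omega$ which are at distance greater than $2a$ from all the others. The field $W$ is stationary and takes values in $[0,\epsilon]$. For fixed $a$, each of its derivatives has a deterministic bound. Let $(y_t,v_t)$ be the trajectory in this potential from $(y,v)$. We claim that
\begin{equation} \lim_{t \rightarrow \infty} \lim_{a \rightarrow 0} \E \int \frac{|y_t - y|^2}{t^2} d\gamma(v) = 0. \label{slow} \end{equation}
By stationarity we may take $y = 0$. Since $|v_t|^2 \leq |v|^2 + 2\epsilon$, dominated convergence allows us to fix $v \neq 0$. Put $u := |v|$.

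Consider the random flight $z_t$ which starts at the origin with velocity $v$ and moves at speed $u$ along segments of independent exponential lengths $l_1, l_2, \ldots$ of mean $1$. At the end of the $i$-th segment it turns according to \eqref{deflect}, with $b_i$ uniform in the unit ball orthogonal to the current direction. By symmetry, each turn multiplies the expected direction by $\E \cos \theta < 1$. Thus $\E (\dot z_t \cdot \dot z_r) = u^2 e^{-\beta |t-r|}$ with $\beta := u (1 - \E \cos \theta) > 0$, and so $\E |z_t|^2 \leq 2 u^2 t / \beta$. To prove \eqref{slow}, it suffices to show that $y_t \rightarrow z_t$ in distribution as $a \rightarrow 0$.

Fix $n$ and data $\xi = (l_1,b_1,\ldots,l_n,b_n)$. Build a path $\Gamma_a(\xi)$ as follows. Leave the origin with velocity $v$ and travel a distance $l_1$. Enter a ball of radius $a$ with impact vector $a b_1$, and follow the scattering orbit until it exits. Then travel a distance $l_2$, and continue in this way until leaving the $n$-th ball. The center of the $i$-th ball is
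\[ c_i = p + \left( l_i + a \sqrt{1 - |b_i|^2} \right) e + a b_i, \]
where the starting point $p$ and direction $e$ of the $i$-th segment depend only on the earlier data. Hence $\xi \mapsto (c_1,\ldots,c_n)$ is injective, and $dc_1 \cdots dc_n = a^{(d-1)n} d\xi$.

Call $\xi$ \emph{admissible} if the $c_i$ are more than $2a$ apart and $\Gamma_a(\xi)$ meets each closed ball only during the corresponding passage. Almost every $\xi$ is admissible for all small $a$. Indeed, as $a \rightarrow 0$ the path converges, together with its time parametrization, to the broken line of the random flight. It is enough to know that no vertex of that line lies on a segment which is not adjacent to it. Given such a vertex and segment, consider the neighbor of the segment which lies toward the vertex along the path. By \eqref{deflect} the two segments are not parallel. With all other data fixed, the vertex can therefore lie on the given segment for at most one value of the length of this neighbor.

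Suppose that $\xi$ is admissible, that $c_1,\ldots,c_n \in \omega$, and that $\omega$ has no other point within $a$ of $\Gamma_a(\xi)$ or within $2a$ of some $c_i$. Then the true trajectory begins with $\Gamma_a(\xi)$. In particular, this happens for at most one $\xi$. The excluded region has volume at most $\kappa a^{d-1} \sum l_i + C_n a^d$. By the Mecke formula for Poisson processes, the probability that it happens for some $\xi$ in a given set $G$ is at least
\[ \int_{G \cap \{ \xi \mbox{\scriptsize{ admissible}} \}} \kappa^{-n} \exp \left( - \sum l_i - C_n a / \kappa \right) d\xi. \]
As $a \rightarrow 0$, this density converges almost everywhere to $\kappa^{-n} e^{-\sum l_i}$, which is the probability density of $\xi$ for the random flight. So the data of the first $n$ collisions converge in total variation. Choosing $n$ so large that $\sum l_i > ut$ with probability near $1$, we conclude that $y_t \rightarrow z_t$ in distribution. This proves \eqref{slow}.

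Now fix $t$ and $a$ so that the expectation in \eqref{slow} is at most $\delta^2/4$. Let $\zeta : \R \rightarrow [0,1]$ be smooth, compactly supported, and equal to $1$ on $[0,N]$. Define
\[ \chi(y,v) := \zeta \left( W(y) + \tfrac12 |v|^2 \right) \int_0^t \left( 1 - \frac{r}{t} \right) v_r \, dr. \]
The required bounds on $\chi$ follow from those on $W$. The operator $T_W$ differentiates along trajectories and annihilates the energy, so an integration by parts in $r$ gives
\[ v + T_W \chi = (1 - \zeta) v + \zeta \, \frac{y_t - y}{t}. \]
For $N$ large this implies \eqref{corrector}.
\end{proof}

We can now prove the theorem. Choose unit balls $B_1, B_2, \ldots$ with disjoint closures. We modify $V_0$ separately in each of them. Fix $n$, a nonzero $\phi \in C_c^\infty(B_n)$, and a cutoff $\eta \in C_c^\infty(B_n)$ with $0 \leq \eta \leq 1$ which equals $1$ near the support of $\phi$. Apply lemma \ref{medium} with $\epsilon/n$ in place of $\epsilon$. For $\ell > 0$ define, on $B_n$,
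\[ V(x) := V_0(x) + \eta(x) W(x/\ell), \qquad g(x,v) := \phi(x) + \ell \, \nabla \phi(x) \cdot \chi(x/\ell,v). \]
Then $g \in \mathcal{D}$, and the force on the support of $g$ is $-\nabla V_0(x) - \ell^{-1} \nabla W(x/\ell)$. Direct computation gives
\[ Tg = \nabla \phi \cdot (v + T_W \chi) + \ell \left[ v \cdot (\nabla^2 \phi) \chi - \nabla V_0 \cdot \nabla_v (\nabla \phi \cdot \chi) \right], \]
where $\chi$ and $T_W \chi$ are evaluated at $(x/\ell,v)$. For fixed $\delta$, the second term, the function $\SF g$, and the difference $g - \phi$ are all $O(\ell)$ uniformly, with deterministic constants. By \eqref{corrector} and the inequality $V \geq V_0$, for each $\ell$ there is a realization of the medium such that
\[ \|Tg\| + \|\SF g\| \leq \delta \left( \int |\nabla \phi|^2 e^{-V_0} dx \right)^{1/2} + O(\ell). \]
On the other hand,
\[ \|g\| \geq e^{-\epsilon/2} \left( \int \phi^2 e^{-V_0} dx \right)^{1/2} - O(\ell). \]
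Choosing first $\delta$ and then $\ell$ small, we obtain a function $g_n := g$ with $\|Tg_n\| + \|\SF g_n\| \leq \|g_n\|/n$.

Set $V := V_0$ outside the balls. The resulting potential is smooth and confining, it satisfies $0 \leq V - V_0 \leq \epsilon/n$ on $B_n$, and \eqref{quasimode} holds. \qed

\section{The proof of theorem \ref{condthm}}

This theorem rests on a different obstruction. Particles with Gaussian velocities cross a surface at a rate bounded by its weighted area, so hypocoercivity requires an isoperimetric inequality. The corresponding fact for lifted Markov chains is due to Chen, Lov\'{a}sz, and Pak \cite{clp}. We write $\per(K)$ for the Euclidean perimeter of $K$ and $|K|$ for its volume.

\begin{lemma} \label{perimeter}
Let $V$ be confining. Suppose that there are disjoint compact sets $K_n$ of positive volume such that
\[ \per(K_n) \sup_{K_n} e^{-V} = o(\mu(K_n)). \]
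Then $V$ is stagnant.
\end{lemma}
\begin{proof}
If $f \in C_c^\infty(\R^d)$, then $Lf = v \cdot \nabla f$ for every choice of $S$. Since $P_t$ is a contraction on $L^1(\nu)$,
\[ \|P_t f - f\|_{L^1(\nu)} \leq t \|v \cdot \nabla f\|_{L^1(\nu)} \leq t \int |\nabla f| d\mu. \]
Apply this to mollifications of the indicator function $\mathbf{1}_K$ of a compact set. By the continuity of $V$, we obtain in the limit
\[ \ang{P_t \mathbf{1}_K, \mathbf{1}_K} \geq \mu(K) - t \per(K) \sup_K e^{-V}. \]
Thus the normalized indicator functions of the $K_n$ satisfy \eqref{stagnant}.
\end{proof}

If $h := e^{-sV}$, then
\begin{equation} \frac{\Delta h}{h} = s \left( s |\nabla V|^2 - \Delta V \right). \label{subsol} \end{equation}
So \eqref{cond} says that $h$ is a strong subsolution at infinity. This might seem to prevent $h$ from being nearly constant on a large region. In dimension three and higher, however, such a region can be fed through thin tubes whose total surface area is negligible.

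\begin{lemma} \label{block}
Let $d \geq 3$. There is an absolute constant $C_0$ with the following property. For all $\lambda, r \geq 2$ and $\delta > 0$, there are a nonnegative function $h \in C_c^\infty(\R^d)$ and a compact set $K \subset \{|x| > r\}$ of positive volume such that
\begin{enumerate}
\item $h > 0$ on $\{|x| \leq r\}$, and $\Delta h \geq \lambda h$ on $\{|x| \geq 1\}$;
\item $1 \leq h \leq C_0$ on $K$, and $\per(K) \leq \delta |K|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $G$ be the fundamental solution of $\lambda - \Delta$ which decays at infinity. It is positive, it is real-analytic away from the origin, and it satisfies $\lambda \int G = 1$ and $G(x) \lesssim |x|^{2-d}$. Let $Q \subset \{|x| > r\}$ be a closed cube of side $R := 8d/\delta$ with edges parallel to the axes. Let $Q^*$ be a cube so large that
\[ \frac34 \leq \lambda \int_{Q^*} G(x-y) dy \leq 1 \quad \mbox{for all } x \in Q. \]
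Fix an exponent $\beta$ with
\[ \frac{d-1}{d-2} < \beta < \frac{d}{d-2}. \]
For small $\ell$, consider the lines parallel to the $x_d$-axis through the points of $\ell \Z^d$. Let $K$ be obtained from $Q$ by removing the open cylinders of radius $\ell^\beta$ about these lines. The complement of $K$ is connected. The removed part of $Q$ has volume $O(\ell^{(\beta-1)(d-1)})$ and lateral area $O(\ell^{\beta(d-2)-(d-1)})$, and both of these tend to zero with $\ell$. Hence $\per(K) \leq \delta |K|$ for small $\ell$.

Next let $Z := \ell \Z^d \cap Q^*$ and
\[ w(x) := \lambda \ell^d \sum_{z \in Z} G(x-z). \]
Fix $\rho > 0$ and let $x \in K$. The terms with $|x-z| < \ell$ contribute $O(\ell^{d - \beta(d-2)})$, which tends to zero. Those with $\ell \leq |x-z| < \rho$ contribute $O(\rho^2)$. The remaining terms form a Riemann sum. It follows that $w(x) - \lambda \int_{Q^*} G(x-y) dy \rightarrow 0$ uniformly on $K$. We fix $\ell$ so small that $\frac23 \leq w \leq \frac43$ on $K$.

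We now move the poles of $w$ close to the origin by the Runge argument of Lax and Malgrange \cite{lax,malgrange}. Suppose that a signed measure $m$ on $K$ annihilates $G(\cdot - y)$ for all $|y| < \frac14$. The function $G * m$ is real-analytic on the connected open set $\R^d \setminus K$ and vanishes on a ball, so it vanishes on all of $\R^d \setminus K$. This set contains $Z$, so $m$ annihilates $w$. By the Hahn--Banach theorem there is a finite linear combination $\tilde w$ of the functions $G(\cdot - y)$, $|y| < \frac14$, such that $\frac12 \leq \tilde w \leq \frac32$ on $K$.

Fix a smooth convex function $\Psi$ which vanishes on $(-\infty,\frac14]$, is positive elsewhere, and has $\Psi(\frac12) = 1$. If $\Delta u = \lambda u$, convexity gives
\[ \Delta \Psi(u) \geq \lambda u \Psi'(u) \geq \lambda \Psi(u). \]
Choose $M$ so that $MG \geq 1$ on $\{0 < |x| \leq r\}$, and then $\tau > 0$ so that $\tau \Psi(MG) \leq 1$ on $K$. On $\{|x| \geq \frac12\}$ define
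\[ h := \Psi(\tilde w) + \tau \Psi(MG). \]
This function vanishes for large $|x|$, because $\tilde w$ and $G$ tend to zero. Extend it to the remaining ball as a smooth positive function. The conclusions hold with $C_0 := \Psi(\frac32) + 1$.
\end{proof}

To prove the theorem, apply lemma \ref{block} repeatedly. At the $n$-th step take $\lambda = n+1$ and $\delta = 1/n$, and take $r \geq n+1$ so large that the ball of radius $r$ contains the supports of all the earlier functions. Call the results $h_n$ and $K_n$. The sets $K_n$ are disjoint, and $h_j = 0$ on $K_n$ for $j < n$.

Let $h := \sum c_n h_n$. We choose the constants $c_n > 0$ to decrease so quickly that three things hold: the series and all its derivatives converge uniformly, $h^{1/s}$ is integrable, and $\sum_{j > n} c_j h_j \leq c_n$ for every $n$. Then $h$ is smooth, bounded, and everywhere positive, so $V := -s^{-1} \log h$ is confining.

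Outside the supports of $h_1,\ldots,h_n$ we have $\Delta h \geq n h$. By \eqref{subsol}, the potential $V$ satisfies \eqref{cond}. On $K_n$ we have $c_n \leq h \leq (C_0+1) c_n$, and therefore
\[ \per(K_n) \sup_{K_n} e^{-V} \leq \frac{(C_0+1)^{1/s}}{n} \mu(K_n). \]
Lemma \ref{perimeter} shows that $V$ is stagnant. \qed

\section{The proof of corollary \ref{hncor}}

When $d \geq 2$, the first assertion follows from theorem \ref{densethm} with $V_0 = \frac12 |x|^2$, together with Gross's inequality \cite{gross} and comment 2. The other two cases use narrow wells. A particle leaves such a well only after collisions have raised its energy, and this takes no less time when the well is made narrower. The effect goes back to Kramers \cite{kramers}. Throughout this section, $\zeta : \R \rightarrow [0,1]$ is smooth, equal to $1$ on $(-\infty,-1]$, and equal to $0$ on $[0,\infty)$.

Suppose that $d = 1$. For $n \geq 10$ let $J_n := [n, n + \frac1n]$, and let $I_n$ be a closed interval in its interior with $|J_n \setminus I_n| \leq n^{-2}$. Let $\Theta$ be a smooth diffeomorphism of $\R$ such that
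\[ \Theta' = e^{-n} \mbox{ on } I_n, \qquad e^{-n} \leq \Theta' \leq 1 \mbox{ on } J_n, \qquad \Theta' = 1 \mbox{ off } \bigcup J_n. \]
Define $V$ by $V(\Theta(y)) := \frac12 y^2 + \log \Theta'(y)$. This potential is confining, and $\mu$ is the image of $e^{-y^2/2} dy$ under $\Theta$. The map $f \mapsto f \circ \Theta$ preserves $L^2$ norms and does not increase the Dirichlet integral. Hence $\mu$ inherits from the Gaussian both the logarithmic Sobolev inequality and the compact embedding of the form domain in $L^2$.

At the endpoints of $\Theta(J_n)$ we have $V \geq \frac12 n^2$, while $V \leq \frac12 n^2 + 2 - n$ on $\Theta(I_n)$. Let
\[ g_n(x,v) := \mathbf{1}_{\Theta(J_n)}(x) \, \zeta \left( V(x) + \tfrac12 v^2 - \tfrac12 n^2 + 1 \right). \]
Then $g_n \in C_c^\infty$, $T g_n = 0$, and $|\SF g_n| \lesssim 1 + v^2$. On the set where $x \in \Theta(I_n)$ and $\frac12 v^2 < n - 4$, we have $g_n = 1$ and $\SF g_n = 0$. The proportion of the $\nu$-measure of $\Theta(J_n) \times \R$ lying outside this set tends to zero. By the Cauchy--Schwarz inequality $\|\SF g_n\| = o(\|g_n\|)$, so \eqref{quasimode} holds and $V$ is stagnant.

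We come finally to the polynomial. Write $q(s) := s^3 - 3s$ and $x' := (x_3,\ldots,x_d)$, so that $V = q(x_1 x_2) + \frac12 |x'|^2$. The one-dimensional Witten Laplacian of $q$ has discrete spectrum, since $\frac14 (q')^2 - \frac12 q'' \rightarrow \infty$. Zero is not an eigenvalue, since $e^{-q}$ is not integrable. So there is a $\lambda > 0$ such that
\[ \lambda \int f^2 e^{-q} ds \leq \int (f')^2 e^{-q} ds \]
for all $f \in C_c^\infty(\R)$. Rescale this inequality in $x_2$ for fixed $x_1$, and in $x_1$ for fixed $x_2$. For $f \in C_c^\infty(\R^d)$ this gives
\[ \lambda \int (x_1^2 + x_2^2) f^2 d\mu \leq \int |\nabla f|^2 d\mu. \]
The usual Gaussian estimate bounds $\int |x'|^2 f^2 d\mu$ by a multiple of $\int (f^2 + |\nabla f|^2) d\mu$. By Rellich's theorem, the Witten Laplacian of $V$ has compact resolvent.

On the other hand, $q$ has a local minimum $q(1) = -2$ and a local maximum $q(-1) = 2$. The function
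\[ F(s,p) := \mathbf{1}_{\{s > -1\}} \, \zeta \left( q(s) + \tfrac12 p^2 \right) \]
is thus smooth, nonzero, and compactly supported, and it satisfies $p \, \partial_s F - q'(s) \partial_p F = 0$. Fix a nonzero function $\phi \in C_c^\infty$ of the variables $(x_1,v_1,x',v')$, supported where $|x_1| < \frac12$, and let
\[ g_n := F(x_1 x_2, v_2) \, \phi(x_1 - n, v_1, x', v'). \]
These functions have disjoint supports, on which $x_2 = O(1/n)$. When $T$ is applied to the first factor, the terms of order $n$ cancel:
\[ T \left[ F(x_1 x_2,v_2) \right] = x_1 \left( v_2 \, \partial_s F - q' \, \partial_p F \right) + v_1 x_2 \, \partial_s F = v_1 x_2 \, \partial_s F. \]
The only other term of $T$ which involves $q$ is $-x_2 q'(x_1 x_2) \partial_{v_1}$, and its coefficient is $O(1/n)$ on the support. Hence $L g_n$ is bounded uniformly in $n$, where $L = T + \SF$.

The support of $g_n$ has $\nu$-measure $O(1/n)$, and the substitution $s = x_1 x_2$ shows that $\|g_n\|^2 \gtrsim 1/n$. The functions $g_n / \|g_n\|$ are therefore orthonormal and bounded in the graph norm of $L$. It follows that the resolvent of $L$ is not compact. \qed

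\begin{thebibliography}{99}

\bibitem{bensaid}
M.~Ben Said, \emph{Global subelliptic estimates for Kramers--Fokker--Planck operators with some class of polynomials}, J. Inst. Math. Jussieu \textbf{21} (2022).

\bibitem{bnv}
M.~Ben Said, F.~Nier, and J.~Viola, \emph{Quaternionic structure and analysis of some Kramers--Fokker--Planck operators}, Asymptot. Anal. \textbf{119} (2020).

\bibitem{clw}
Y.~Cao, J.~Lu, and L.~Wang, \emph{On explicit $L^2$-convergence rate estimate for underdamped Langevin dynamics}, Arch. Ration. Mech. Anal. \textbf{247} (2023).

\bibitem{clp}
F.~Chen, L.~Lov\'{a}sz, and I.~Pak, \emph{Lifting Markov chains to speed up mixing}, Proc. 31st ACM Symposium on Theory of Computing, 1999, 275--281.

\bibitem{dms}
J.~Dolbeault, C.~Mouhot, and C.~Schmeiser, \emph{Hypocoercivity for linear kinetic equations conserving mass}, Trans. Amer. Math. Soc. \textbf{367} (2015), 3807--3828.

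\bibitem{el}
A.~Eberle and F.~L\"{o}rler, \emph{Relaxation times of non-reversible Markov processes}, arXiv:2607.10801.

\bibitem{gallavotti}
G.~Gallavotti, \emph{Rigorous theory of the Boltzmann equation in the Lorentz gas}, Nota interna 358, Istituto di Fisica, Universit\`{a} di Roma, 1972.

\bibitem{gressman}
P.~T. Gressman, \emph{Fractional Poincar\'{e} and logarithmic Sobolev inequalities for measure spaces}, J. Funct. Anal. \textbf{265} (2013), 867--889.

\bibitem{gs}
P.~T. Gressman and R.~M. Strain, \emph{Global classical solutions of the Boltzmann equation without angular cut-off}, J. Amer. Math. Soc. \textbf{24} (2011).

\bibitem{gross}
L.~Gross, \emph{Logarithmic Sobolev inequalities}, Amer. J. Math. \textbf{97} (1975), 1061--1083.

\bibitem{hkl}
D.~Han-Kwan and M.~L\'{e}autaud, \emph{Geometric analysis of the linear Boltzmann equation I. Trend to equilibrium}, Ann. PDE \textbf{1} (2015).

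\bibitem{haraux}
A.~Haraux, \emph{Une remarque sur la stabilisation de certains syst\`{e}mes du deuxi\`{e}me ordre en temps}, Portugal. Math. \textbf{46} (1989), 245--258.

\bibitem{hn}
B.~Helffer and F.~Nier, \emph{Hypoelliptic estimates and spectral theory for Fokker--Planck operators and Witten Laplacians}, Lecture Notes in Mathematics, vol. 1862, Springer, 2005.

\bibitem{herau}
F.~H\'{e}rau, \emph{Hypocoercivity and exponential time decay for the linear inhomogeneous relaxation Boltzmann equation}, Asymptot. Anal. \textbf{46} (2006), 349--359.

\bibitem{hn2004}
F.~H\'{e}rau and F.~Nier, \emph{Isotropic hypoellipticity and trend to equilibrium for the Fokker--Planck equation with a high-degree potential}, Arch. Ration. Mech. Anal. \textbf{171} (2004), 151--218.

\bibitem{hs}
R.~Holley and D.~Stroock, \emph{Logarithmic Sobolev inequalities and stochastic Ising models}, J. Statist. Phys. \textbf{46} (1987), 1159--1194.

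\bibitem{hormander}
L.~H\"{o}rmander, \emph{Hypoelliptic second order differential equations}, Acta Math. \textbf{119} (1967), 147--171.

\bibitem{kramers}
H.~A. Kramers, \emph{Brownian motion in a field of force and the diffusion model of chemical reactions}, Physica \textbf{7} (1940), 284--304.

\bibitem{lax}
P.~D. Lax, \emph{A stability theorem for solutions of abstract differential equations, and its application to the study of the local behavior of solutions of elliptic equations}, Comm. Pure Appl. Math. \textbf{9} (1956), 747--766.

\bibitem{li}
W.-X. Li, \emph{Compactness criteria for the resolvent of the Fokker--Planck operator}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{18} (2018).

\bibitem{malgrange}
B.~Malgrange, \emph{Existence et approximation des solutions des \'{e}quations aux d\'{e}riv\'{e}es partielles et des \'{e}quations de convolution}, Ann. Inst. Fourier \textbf{6} (1956), 271--355.

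\bibitem{mw}
P.~Monmarch\'{e} and L.~Wang, \emph{On the entropic convergence for piecewise deterministic samplers: speedup and obstruction}, arXiv:2606.26086.

\bibitem{mrs}
C.~Mouhot, E.~Russ, and Y.~Sire, \emph{Fractional Poincar\'{e} inequalities for general measures}, J. Math. Pures Appl. \textbf{95} (2011), 72--84.

\bibitem{spohn}
H.~Spohn, \emph{The Lorentz process converges to a random flight process}, Comm. Math. Phys. \textbf{60} (1978), 277--290.

\bibitem{villani}
C.~Villani, \emph{Hypocoercivity}, Mem. Amer. Math. Soc. \textbf{202} (2009), no.~950.

\bibitem{wu}
L.~Wu, \emph{Large and moderate deviations and exponential convergence for stochastic damping Hamiltonian systems}, Stochastic Process. Appl. \textbf{91} (2001), 205--238.

\end{thebibliography}
\end{document}
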